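\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title{The shadow-vertex simplex method has\\ exponential relative smoothed complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spielman and Teng proved that the shadow-vertex simplex method has polynomial smoothed complexity under dense Gaussian noise. They asked whether the simplex method remains polynomial when each coefficient is instead multiplied by a random weight close to one. We answer this question in the negative for the shadow-vertex method. We construct sparse linear programs on which it takes exponentially many pivots for every choice of weights between $1/2$ and $2$. The bounds cover a fixed shadow plane, a random auxiliary objective, and the two-phase interpolation procedure used in current smoothed analyses. The first and third bounds also hold under zero-preserving additive noise. We then show that adaptive choices and restarts do not help. For every $K$ there is a program with $d$ variables and $O(Kd)$ constraints on which every concatenation of $K$ shadow paths from the starting vertex to an optimum has at least $2^{d-4}$ edges, even if the paths are chosen after the weights are seen.
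\end{abstract}

\tableofcontents

\section{Introduction}

Consider a linear program in inequality form,
\begin{equation}\label{eq:lp}
\text{maximize } \ip{c}{x}\quad\text{subject to } Ax\le b,
\end{equation}
where $A\in\R^{m\times d}$, $b\in\R^m$ and $c\in\R^d$. The simplex method walks along edges of the feasible polyhedron until it reaches an optimal vertex. The shadow-vertex rule \citep{GS,Borgwardt} starts at a vertex that maximizes an auxiliary objective $z$ and follows the maximizers of
\begin{equation}\label{eq:homotopy}
(1-\lambda)z+\lambda c,\qquad 0\le\lambda\le1 .
\end{equation}
\citet{ST} showed that an algorithm built on this rule takes polynomially many pivots in expectation when Gaussian noise is added to every entry of $A$ and $b$.

Such noise makes a sparse program dense. To avoid this, one can start from nominal data $(\bar A,\bar b,\bar c)$ and replace each nonzero entry $\bar a$ by $W\bar a$, with a separate weight $W$ for each entry. Spielman and Teng proposed two schemes of this kind. \emph{Relative} perturbations take
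\begin{equation}\label{eq:rel}
W=1+\sigma G,
\end{equation}
with independent standard normal variables $G$. \emph{Zero-preserving} perturbations add noise of a common size to the nonzero entries of $(\bar A,\bar b)$, which amounts to
\begin{equation}\label{eq:zp}
W=1+\sigma\rho\, G/\bar a ,
\end{equation}
where $\rho$ is the largest Euclidean norm of a row of $(\bar A,\bar b)$. Their paper closes by asking whether the simplex method has polynomial relative smoothed complexity, that is, whether the expected number of pivots under (\ref{eq:rel}) is bounded by a polynomial in $d$, $m$ and $1/\sigma$. \citet{Roughgarden} also singles out the extension of their theorem to sparsity-preserving perturbations as an important open question.

We show that the theorem does not extend. Under relative perturbations, the shadow-vertex method needs exponentially many pivots
\begin{itemize}
\item with a fixed auxiliary objective (also under zero-preserving perturbations);
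\item with a Gaussian auxiliary objective;
\item in the two-phase interpolation procedure (also under zero-preserving perturbations);
\item from a prescribed starting vertex, with \emph{every} auxiliary objective, and even when (\ref{eq:homotopy}) is replaced by an arbitrary polygonal path with $m/(8d)$ segments.
\end{itemize}
The last statement is the main result. We do not prove a lower bound for all pivot rules; Section~\ref{sec:allrules} describes what remains open. Two lines of earlier work are relevant.

\subsection{Shadows in smoothed analysis}

The bound of \citet{ST} has been improved several times, notably by \citet{Vershynin}, \citet{DH} and \citet{BH}. All these analyses concern the shadow-vertex rule. The three later algorithms first solve the program with right-hand side $\mathbf 1$ and then interpolate from $\mathbf 1$ to $b$. Random auxiliary objectives are used by \citet{KS} and \citet{BH}, and paths made of several segments by \citet{DHae}.

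Less is known about perturbations that preserve sparsity. \citet{DST} showed that neither (\ref{eq:rel}) nor (\ref{eq:zp}) makes the condition number of a linear program polynomially bounded. \citet{KS} and \citet{BBHK} perturb only the right-hand side. They obtain polynomial shadow bounds under assumptions on the roundness or the scaling of the feasible region. The result closest to our question is the observation of \citet{BBHK} that the cube of \citet{KM} remains exponential for Bland's rule under both schemes. That observation does not address the shadow-vertex rule, for which the polynomial smoothed bounds were proved.

\subsection{Connection to worst-case constructions}

Without perturbation, exponentially long shadow paths go back to \citet{Murty} and \citet{Goldfarb}; see also the deformed products of \citet{AZ} and the sparse examples of \citet{GHOT}. Our basic cube has the three-term form of Goldfarb's. Our way of counting its pivots is the familiar doubling argument for iterated tent maps.

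\citet{Black} constructed programs on which every shadow path from a given vertex is long, and \citet{BX} constructed polytopes on which all coherent monotone paths are long. The idea of restricting the auxiliary objective by means of a narrow normal cone comes from Black's work. Those results concern unperturbed data and a single segment of objectives. Our construction forces every path through many narrow cones in succession, and it uses no exact relations among the coefficients. To our knowledge, the resulting bound for many segments is new even without perturbation.

Section~\ref{sec:setup} gives the assumption on the weights and the definition of a shadow path. Section~\ref{sec:main} presents the constructions and results, and Section~\ref{sec:discuss} discusses their scope. All proofs are in Appendix~\ref{sec:app}, and none relies on the papers cited above.

\section{Problem Setup}\label{sec:setup}

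The \emph{weighted} version of a nominal program is obtained by multiplying each nonzero entry of $\bar A$, $\bar b$ and $\bar c$ by its own weight. Our only assumption is
\begin{equation}\label{eq:weights}
\tfrac12\le W\le 2\qquad\text{for every weight } W .
\end{equation}

\noindent\textbf{Comments on the assumption.} The weights may be dependent or chosen by an adversary. Leaving an entry unperturbed corresponds to $W=1$. If a row is divided by one of its weights, its entries stay within a factor $4$ of their nominal values.

\medskip
\noindent\textbf{Probability space.} Theorems~\ref{thm:fixed}--\ref{thm:multi} hold for each fixed array of weights satisfying (\ref{eq:weights}). The probability in Theorem~\ref{thm:random} refers only to the auxiliary objective, which is independent of the weights. The weights are random in Theorem~\ref{thm:smoothed}.

\medskip
\noindent\textbf{Shadow paths.} Let $q_0,\dots,q_L$ be a path in the graph of a pointed polyhedron $P\subset\R^d$. We call it a \emph{shadow path} if there are an affine map $h:[0,1]\to\R^d\setminus\{0\}$ and numbers $0\le\lambda_1\le\dots\le\lambda_L\le 1$ such that every point of the edge $[q_{i-1},q_i]$ maximizes $\ip{h(\lambda_i)}{\cdot}$ over $P$. Since normal cones are convex,
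\begin{equation}\label{eq:order}
q_i \text{ maximizes } h(\lambda)\quad\text{for all }\lambda\in[\lambda_i,\lambda_{i+1}].
\end{equation}
It is a shadow path \emph{from $z$ to $c$} if, in addition, $q_0$ maximizes $z=h(0)$ and $q_L$ maximizes $c=h(1)$. Then (\ref{eq:order}) also holds for $i=0$ and $i=L$, with $\lambda_0=0$ and $\lambda_{L+1}=1$. The definition permits any tie-breaking rule. We count only edges, so degenerate pivots are free.

\medskip
\noindent\textbf{Other notation.} Throughout, $n\ge3$ is an integer and
\[
N=2^{n-2},\qquad \alpha=2^{-7},\qquad \beta=2^{-22},\qquad \epsilon=2^{-50n},\qquad M=\epsilon^{-3}.
\]
We write $e_j$ for the $j$th coordinate vector and set $x_0=x_{-1}=0$. An inequality containing $\pm$ stands for two rows, which receive separate weights.

\section{Main Results}\label{sec:main}

\subsection{One-segment Procedure}

Let $Q\subset\R^n$ be a weighted version of the polytope
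\begin{equation}\label{eq:cube}
\pm x_j+\alpha x_{j-1}-\beta x_{j-2}\le1,\qquad j=1,\dots,n .
\end{equation}
For $s>0$, call $x\in Q$ \emph{nearly optimal at slope $s$} if
\[
x_{n-1}+sx_n\ \ge\ \max_{\xi\in Q}\,(\xi_{n-1}+s\xi_n)-2^{-25n}.
\]
We first show that the first coordinate of such a point must oscillate as $s$ increases.

\begin{proposition}\label{prop:cube}
Assume (\ref{eq:weights}). Then $Q\subset[-5,5]^n$, and there are slopes
\[
1=s_0<s_1<\dots<s_N=2^{10}
\]
and alternating signs $\tau_0,\dots,\tau_N\in\{-1,1\}$ such that every point that is nearly optimal at slope $s_i$ has $\sgn x_1=\tau_i$.
\end{proposition}

The slopes depend on the weights. We obtain them from the intermediate value theorem and never need to locate them, which is why the weights may vary by a constant factor.

\begin{thm}\label{thm:fixed}
\textbf{(Fixed Auxiliary Objective)} Assume (\ref{eq:weights}) and let $\bar c=e_n$. Every shadow path on $Q$ from $e_{n-1}$ to $c$ has at least $2^{n-2}$ edges. The projection of $Q$ onto its last two coordinates has more than $2^{n-2}$ vertices.
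\end{thm}

The system (\ref{eq:cube}) has right-hand side $\mathbf 1$, at most three variables per row, and coefficients that do not depend on $n$. Programs with right-hand side $\mathbf 1$ and a fixed plane are the setting of the shadow bound of \citet{ST}.

A random auxiliary objective is defeated by a change of scale. Let $Q^\epsilon$ be a weighted version of (\ref{eq:cube}) in which the first $n-2$ columns have been divided by $\epsilon$.

\begin{thm}\label{thm:random}
\textbf{(Random Auxiliary Objective)} Assume (\ref{eq:weights}), and let $\bar c=e_n$ and $Z\sim \mathcal N(0,I_n)$. With probability at least $1/13$, every shadow path on $Q^\epsilon$ from $Z$ to $c$ has at least $2^{n-2}$ edges.
\end{thm}

\subsection{Two-phase Procedure}

The second phase of the algorithms of \citet{Vershynin}, \citet{DH} and \citet{BH} follows the optimal solutions $y(\lambda)$ of
\begin{equation}\label{eq:interp}
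\text{maximize }\ip{c}{y}\quad\text{subject to } Ay\le(1-\lambda)\mathbf 1+\lambda b
\end{equation}
as $\lambda$ increases from $0$ to $1$. It pivots in the polyhedron of feasible pairs $(y,\lambda)$, and each linear piece of the curve $(y(\lambda),\lambda)$ costs a pivot. Take the nominal program
\begin{equation}\label{eq:chain}
\begin{aligned}
\text{maximize }\quad&-\sum_{j=1}^n2^{-20j}y_j\\
\text{subject to }\quad&-y_1\le-1,\\
&-y_j\le0,\qquad -y_j-2^{15}y_{j-1}\le-16,\qquad -y_j+2^{15}y_{j-1}\le2^{10}\qquad(2\le j\le n).
\end{aligned}
\end{equation}

\begin{thm}\label{thm:twophase}
\textbf{(Interpolation)} Assume (\ref{eq:weights}) and let $(A,b,c)$ be a weighted version of (\ref{eq:chain}). Then (\ref{eq:interp}) has a unique optimal solution for every $\lambda\in[0,1]$, and the curve $(y(\lambda),\lambda)$ has at least $2^{n-1}$ linear pieces.
\end{thm}

Because the optimal solutions are unique, the bound does not depend on how the first phase is carried out. It is also unaffected by multiplying $(A,b)$ by a positive constant, as is done to normalize the rows. That only reparametrizes the right-hand sides in (\ref{eq:interp}) and multiplies each by a positive factor, so the sequence of optimal bases is the same.

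\subsection{Multi-segment Procedure}

We now let the algorithm choose its auxiliary objective with full knowledge of the weights, and change direction several times. Fix an integer $K\ge1$. The variables are $u,v\in\R$ and $x\in\R^n$, and we use the abbreviations
\[
t_k=M^{-k}u,\qquad t_k'=M^kv .
\]
Let $P\subset\R^{n+2}$ be a weighted version of the system consisting of $u\ge0$, $v\ge0$ and
\begin{align}
t_{k+1}+t_k'\pm\epsilon x_j&\ge1 &&(0\le k\le K,\ 1\le j\le n),\label{eq:gate}\\
\pm x_j+\alpha x_{j-1}-\beta x_{j-2}&\le1+\epsilon t_k+\epsilon t_k' &&(1\le k\le K,\ 1\le j\le n),\label{eq:block}\\
t_k+\epsilon t_k'+x_{n-1}\ge128,\qquad \epsilon t_k+t_k'+x_n&\ge128 &&(1\le k\le K).\label{eq:link}
\end{align}
The objective is to minimize $v$. There are at most $8nK$ rows, each with at most five variables. All nonzero nominal entries are signed powers of two with exponents of size $O(nK)$.

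The polyhedron $P$ contains no line. Its faces $\{u=0\}$ and $\{v=0\}$ are nonempty, as one sees by taking $x=0$ and the remaining variable large. The second face is the set of optimal solutions.

\begin{thm}\label{thm:multi}
\textbf{(Arbitrary Auxiliary Objectives and Restarts)} Assume (\ref{eq:weights}). Suppose that a path in the graph of $P$ starts at a vertex with $u=0$, ends at a vertex with $v=0$, and is a concatenation of at most $K$ shadow paths. Then it has at least $2^{n-2}$ edges.
\end{thm}

The path need not be monotone, and the objective may jump between consecutive shadow paths. For $K=1$, the theorem says that every auxiliary objective at the starting vertex gives an exponentially long run. Remark~\ref{rmk:bounded} gives a version for bounded polyhedra.

The construction works as follows. Along any such path the ratio $u/v$ moves from $0$ to $\infty$, so it takes each of the values $M,M^3,\dots,M^{2K+1}$. At these values only the rows (\ref{eq:gate}) can be tight, which forces the objective to be almost independent of $x$. This is a convex condition, so it persists along a segment of objectives. A shadow path that spans two consecutive values must therefore sweep through all the slopes of Proposition~\ref{prop:cube} for one of the cubes (\ref{eq:block}).

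We conclude by returning to random weights.

\begin{thm}\label{thm:smoothed}
\textbf{(Smoothed Complexity)} Let $S$ be the number of nonzero entries of the nominal program.
\begin{itemize}
\item[(a)] Under scheme (\ref{eq:rel}) with $0<\sigma\le1/(4\sqrt{\log S})$, each procedure in Theorems~\ref{thm:fixed}--\ref{thm:multi} takes at least $2^{n-2}/26$ pivots in expectation on the corresponding program.
\item[(b)] Under scheme (\ref{eq:zp}) with $0<\sigma\le2^{-25}/\sqrt{\log S}$, the same holds for Theorems~\ref{thm:fixed} and~\ref{thm:twophase}.
\end{itemize}
In none of these cases is the expected number of pivots bounded by a polynomial in $d$, $m$, $1/\sigma$ and the encoding length of the nominal program. Here $K$ may be any function of $n$ with $\log K=o(n)$.
\end{thm}

\section{Discussion}\label{sec:discuss}

\subsection{Dense and Sparse Perturbations}

The cube (\ref{eq:cube}) separates the two kinds of noise. Take $\sigma=2^{-25}/\sqrt{\log S}$. If noise of this size is added to every entry of the matrix, the expected size of the shadow is polynomial by \citet{ST}. If it is added only to the nonzero entries, the expected size is exponential. So the polynomial bound depends on filling in the zeros; destroying numerical coincidences among the existing entries is not enough.

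Theorem~\ref{thm:random} also shows that some assumption on scaling is needed in bounds for random auxiliary objectives, such as those of \citet{KS} and \citet{BBHK}. This remains so when all the nonzero matrix entries are randomly weighted. Theorem~\ref{thm:multi} shows that rescaling the variables is not a general remedy, since an invertible affine map sends shadow paths to shadow paths.

\subsection{Arbitrary Pivot Rules}\label{sec:allrules}

A single edge of $P$ is a shadow path, so every simplex path is a concatenation of shadow paths. Theorem~\ref{thm:multi} is therefore a trade-off that applies to every pivot rule: on $P$, the rule either takes $2^{d-4}$ pivots or follows a path that cannot be divided into $m/(8d)$ shadow paths.

The theorem does not exclude rules that change their objective more often than this. A lower bound on the length of all paths would give a counterexample to the polynomial Hirsch conjecture that is stable under relative perturbations. A counterexample to that conjecture has recently been reported by OpenAI \citep[see][]{CW}. We make no use of it, and we do not know whether a stable one exists.

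\appendix
\section{Proofs}\label{sec:app}

We first establish five lemmas and then prove the results of Section~\ref{sec:main} in order. Assumption (\ref{eq:weights}) is in force in all the lemmas.

After each row of $Q$ is divided by the weight on $x_j$, the rows read
\begin{equation}\label{eq:normal}
\ell_j^\pm(x):=\pm x_j+\alpha_j^\pm x_{j-1}-\beta_j^\pm x_{j-2}\le b_j^\pm,
\end{equation}
where
\[
\alpha_j^\pm\in[2^{-9},2^{-5}],\qquad \beta_j^\pm\in[2^{-24},2^{-20}],\qquad b_j^\pm\in[\tfrac14,4].
\]

\begin{lem}\label{lem:cube}
We have $Q\subset[-5,5]^n$. For every choice of one of the two rows (\ref{eq:normal}) for each $j$, some point of $Q$ makes all the chosen rows tight.
\end{lem}

\begin{proof}
If $|x_{j-1}|,|x_{j-2}|\le5$, then $|\alpha_j^\pm x_{j-1}-\beta_j^\pm x_{j-2}|<0.16$. The two rows of index $j$ then confine $x_j$ to an interval whose left endpoint lies in $[-4.16,-0.09]$ and whose right endpoint lies in $[0.09,4.16]$. Both claims follow by induction on $j$.
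\end{proof}

For $s\in[1,2^{10}]$, define $p_j=p_j(s)$ by
\begin{equation}\label{eq:mult}
p_n=s,\qquad p_{n-1}=1-\alpha_n^+s,\qquad p_j=-\alpha_{j+1}|p_{j+1}|+\beta_{j+2}|p_{j+2}|\quad(1\le j\le n-2).
\end{equation}
Here and below, a missing superscript on $\alpha_i$, $\beta_i$, $b_i$ or $\ell_i$ is the sign of $p_i$, taken to be $+$ when $p_i=0$. A superscript changes only where the corresponding $p_i$ vanishes, so every $p_j$ is continuous in $s$.

\begin{lem}\label{lem:double}
There are slopes $1=s_0<\dots<s_N=2^{10}$ at which $p_1$ alternates in sign and $|p_1|\ge2^{40-25n}$.
\end{lem}

\begin{proof}
Put $\mu_j=\max(|p_j|,|p_{j+1}|)$ for $1\le j\le n-1$. Then $\mu_{n-1}\ge1$. For $j\le n-2$, (\ref{eq:mult}) gives $|p_{j+2}|\le2^{24}(|p_j|+|p_{j+1}|)$, so $\mu_{j+1}\le2^{25}\mu_j$. Hence, for every $s$,
\begin{equation}\label{eq:mu}
\mu_j\ge2^{-25(n-1-j)}>0 .
\end{equation}
Call $s$ \emph{$j$-good} if $|p_{j+1}|\le2^{10}|p_j|$. In that case $|p_j|\ge2^{-10}\mu_j>0$. For $2\le j\le n-1$ we have two facts.
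\begin{itemize}
\item[(i)] If $s$ is $j$-good, then
\[
p_{j-1}\le-2^{-9}|p_j|+2^{-20}\cdot2^{10}|p_j|=-2^{-10}|p_j| .
\]
So $p_{j-1}<0$, and $s$ is $(j-1)$-good.
\item[(ii)] If $p_j=0$, then $p_{j+1}\ne0$ by (\ref{eq:mu}). So $p_{j-1}=\beta_{j+1}|p_{j+1}|>0$, and $s$ is $(j-1)$-good.
\end{itemize}
We claim that, for each $1\le j\le n-1$, there is an increasing list of $2^{n-1-j}+1$ slopes, running from $1$ to $2^{10}$, which are $j$-good and at which $p_j$ alternates in sign.

For $j=n-1$ take the two endpoints, since $p_{n-1}(1)\ge31/32$ and $p_{n-1}(2^{10})\le-1$. Given the list for some $j\ge2$, insert a zero of $p_j$ between each two consecutive slopes. By (i) and (ii), $p_{j-1}$ is negative at the old slopes and positive at the new ones, and all of them are $(j-1)$-good. This proves the claim.

For $j=1$, the slopes in the list satisfy $|p_1|\ge2^{-10}\mu_1\ge2^{40-25n}$.
\end{proof}

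The next lemma identifies the optimal solution of (\ref{eq:interp}).

\begin{lem}\label{lem:greedy}
Let $f_1$ be a constant, let $f_2,\dots,f_n:\R\to\R$ be $2^{17}$-Lipschitz, and let $\gamma_j\in[\frac12\, 2^{-20j},\,2\cdot2^{-20j}]$. Subject to $y_1\ge f_1$ and $y_j\ge f_j(y_{j-1})$, the function $\sum_j\gamma_jy_j$ is minimized only at the point $y^*$ where all these inequalities are tight.
\end{lem}

\begin{proof}
Let $y$ be feasible, with slacks $\delta_1,\dots,\delta_n\ge0$. Then $y_1-y_1^*=\delta_1$, and
\[
|y_j-y_j^*-\delta_j|\le2^{17}|y_{j-1}-y_{j-1}^*|\qquad(j\ge2).
\]
By induction, $|y_j-y_j^*-\delta_j|\le\sum_{i<j}2^{17(j-i)}\delta_i$. Therefore
\[
\sum_j\gamma_j(y_j-y_j^*)\ \ge\ \sum_i\delta_i\Big(\gamma_i-\sum_{j>i}2^{17(j-i)}\gamma_j\Big)\ \ge\ \Big(\frac12-\frac27\Big)\sum_i2^{-20i}\delta_i .
\]
The right side is positive unless $y=y^*$.
\end{proof}

The remaining two lemmas concern $P$. In each of the rows (\ref{eq:gate})--(\ref{eq:link}), increasing $u$ or $v$ increases the slack, and every $t_l$ or $t_l'$ that occurs has a weighted coefficient of at least $\epsilon/2$. For $0\le k\le K$, define the \emph{wall}
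\[
H_k=\{(u,v,x)\in P:\ u=M^{2k+1}v\}.
\]

\begin{lem}\label{lem:wall}
Suppose that a nonzero linear function is maximized over $P$ at a point of $H_k$. Then, for some $Y>0$, it has the form
\[
\ip{g}{x}-\theta\, t_{k+1}-\theta'\,t_k',\qquad \theta,\theta'\in[Y/2,\,2Y],\qquad \|g\|_1\le2\epsilon Y .
\]
\end{lem}

\begin{proof}
At a point of $H_k$ we have $t_{k+1}=t_k'=:r$. Take the row (\ref{eq:gate}) with indices $k,j$ whose last term on the left is $-\epsilon|x_j|$. Its weighted version gives $4r-\frac12\epsilon|x_j|\ge\frac12$. Hence
\[
r\ge\tfrac18,\qquad \|x\|_\infty\le8r/\epsilon .
\]
In particular, $u$ and $v$ are positive.

Now take any row (\ref{eq:block}) or (\ref{eq:link}), or a row (\ref{eq:gate}) whose first index is not $k$. It contains $t_l$ for some $l\le k$, or $t_l'$ for some $l\ge k+1$. Each of these quantities is at least $Mr$, so it contributes at least $\epsilon Mr/2=r/(2\epsilon^2)$ to the slack. The terms in $x$ and the constant term have total absolute value at most
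\[
4\|x\|_\infty+256\le32r/\epsilon+2048r<r/(2\epsilon^2).
\]
So this row is not tight.

Thus only the rows (\ref{eq:gate}) with first index $k$ can be tight. By linear programming duality, the given function is minus a nonnegative combination of their weighted left-hand sides. The sum $Y$ of the multipliers is positive, because the function is nonzero. The stated bounds now follow from (\ref{eq:weights}).
\end{proof}

Fix $1\le k\le K$ and write $t=t_k$, $t'=t_k'$. We use $(t,t',x)$ as coordinates. Let $Q_k$ be the weighted cube obtained from the rows (\ref{eq:block}) with this $k$ by deleting the terms in $t$ and $t'$. After division by a weight, the two rows (\ref{eq:link}) with this $k$ read
\begin{equation}\label{eq:linknormal}
t\ge T(x)-\epsilon\eta\, t',\qquad t'\ge T'(x)-\epsilon\eta'\,t,
\end{equation}
where
\[
T(x)=a-wx_{n-1},\qquad T'(x)=a'-w'x_n,\qquad a,a'\in[32,512],\qquad w,w',\eta,\eta'\in[\tfrac14,4].
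\]

\begin{lem}\label{lem:between}
Suppose that $\theta,\theta'>0$, that $\|g\|_1\le4\epsilon(\theta+\theta')$, and that
\[
s:=\frac{\theta'w'}{\theta w}\in[1,2^{10}].
\]
If $(t,t',x)$ maximizes $\ip{g}{x}-\theta t-\theta't'$ over $P$, then $x$ is a positive multiple of a point of $Q_k$ that is nearly optimal at slope $s$.
\end{lem}

\begin{proof}
Normalize so that $\theta+\theta'=1$. Since $\theta'/\theta\in[2^{-4},2^{14}]$, both $\theta$ and $\theta'$ are at least $2^{-15}$. Put
\[
\Phi(\xi)=\theta T(\xi)+\theta'T'(\xi)=\theta a+\theta'a'-\theta w\,(\xi_{n-1}+s\xi_n),
\]
and let $x^*$ minimize $\Phi$ over $Q_k$. By Lemma~\ref{lem:cube}, $T(x^*)$ and $T'(x^*)$ lie in $[12,532]$.

We check that the comparison point $(T(x^*),T'(x^*),x^*)$ belongs to $P$. It satisfies (\ref{eq:block}) and (\ref{eq:link}) for the index $k$ by construction. Each row (\ref{eq:gate}) contains some $t_l\ge t_k$ or some $t_l'\ge t_k'$. Its weighted left side is therefore at least $6-10\epsilon$, while its right side is at most $2$. Each row (\ref{eq:block}) or (\ref{eq:link}) with an index other than $k$ receives a contribution of at least $6\epsilon M$ to its slack. Its terms in $x$ and its constant term total at most $276$ in absolute value. So all rows hold.

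Now let $(t,t',x)$ be a maximizer and put $\kappa=1+4\epsilon(t+t')$. The weighted right side of each row (\ref{eq:block}) with index $k$ is at most $\kappa$ times its constant term. Hence $\bar x:=x/\kappa\in Q_k$, and $|\ip{g}{x}|\le20\epsilon\kappa$. Comparison with the point above gives
\begin{equation}\label{eq:compare}
\theta t+\theta't'\le\Phi(x^*)+20\epsilon+20\epsilon\kappa .
\end{equation}
It follows that $2^{-15}(t+t')\le533+80\epsilon^2(t+t')$. Therefore
\[
t+t'\le2^{26},\qquad \kappa-1\le2^{28}\epsilon\le1 .
\]
Since $|T(x)-T(\bar x)|\le20(\kappa-1)$, (\ref{eq:linknormal}) yields $t\ge T(\bar x)-21\cdot2^{28}\epsilon$. In the same way, $t'\ge T'(\bar x)-21\cdot2^{28}\epsilon$. Substituting in (\ref{eq:compare}),
\[
\Phi(\bar x)-\Phi(x^*)\le(21\cdot2^{28}+60)\epsilon\le2^{33}\epsilon .
\]
Finally, $\theta w\ge2^{-17}$. So $\bar x_{n-1}+s\bar x_n$ is within $2^{50}\epsilon\le2^{-25n}$ of its maximum over $Q_k$.
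\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cube}]
The inclusion is part of Lemma~\ref{lem:cube}. Comparing the coefficients of each $x_j$ and using (\ref{eq:mult}) gives
\[
x_{n-1}+sx_n=\sum_{j=1}^n|p_j|\,\ell_j(x).
\]
By Lemma~\ref{lem:cube}, the maximum of this function over $Q$ is $\sum_j|p_j|b_j$. So a point that is nearly optimal at slope $s$ satisfies
\[
\sum_{j=1}^n|p_j|\,\big(b_j-\ell_j(x)\big)\le2^{-25n},
\]
and all terms of the sum are nonnegative. Take the slopes of Lemma~\ref{lem:double} and set $\tau_i=\sgn p_1(s_i)$. At $s=s_i$, the term $j=1$ gives $b_1-\tau_ix_1\le2^{-40}$. As $b_1\ge1/4$, we conclude that $\tau_ix_1>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
For $\lambda<1$, the objective $(1-\lambda)e_{n-1}+\lambda c$ is a positive multiple of $e_{n-1}+se_n$, where $s$ increases from $0$ to $\infty$. By (\ref{eq:order}), the path contains, in order, maximizers for the slopes $s_0,\dots,s_N$. Their first coordinates alternate in sign by Proposition~\ref{prop:cube}. Hence the path has at least $N$ edges.

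For each $s_i$, choose an optimal vertex of the projected polygon. No vertex is optimal for two consecutive slopes, since a preimage in $Q$ would have both $x_1>0$ and $x_1<0$. The slopes for which a given vertex is optimal form an interval. So the $N+1$ chosen vertices are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
We have $Q^\epsilon=\operatorname{diag}(\epsilon,\dots,\epsilon,1,1)\,Q$ for a weighted cube $Q$. Consider the event
\[
Z_{n-1}\ge1,\qquad Z_n\le1,\qquad \sum_{j\le n-2}|Z_j|\le2n .
\]
By independence and Markov's inequality, its probability is at least $0.158\cdot0.841\cdot0.6>1/13$.

On this event and for $\lambda<1$, the objective $(1-\lambda)Z+\lambda c$, written in the coordinates of $Q$, is a positive multiple of
\[
x_{n-1}+sx_n+\frac{\epsilon}{Z_{n-1}}\sum_{j\le n-2}Z_jx_j,\qquad s=\frac{Z_n+c_n\lambda/(1-\lambda)}{Z_{n-1}} .
\]
The last term has absolute value at most $10n\epsilon$ on $Q$, and $20n\epsilon\le2^{-25n}$. So every maximizer is nearly optimal at slope $s$ whenever $s\ge1$. The slope increases from a value at most $1$ to $\infty$. The argument for Theorem~\ref{thm:fixed} now gives at least $N$ edges.
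\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twophase}]
Below, each occurrence of $W$ denotes its own weight. For fixed $\lambda$, the rows of (\ref{eq:interp}) say that
\[
y_1\ge\frac{W\lambda-(1-\lambda)}{W}
\]
and that, for $j\ge2$, $y_j$ is at least each of
\begin{equation}\label{eq:three}
-\frac{1-\lambda}{W},\qquad
\frac{16W\lambda-(1-\lambda)-2^{15}Wy_{j-1}}{W},\qquad
\frac{2^{15}Wy_{j-1}-2^{10}W\lambda-(1-\lambda)}{W}.
\end{equation}
The maximum of these three expressions is $2^{17}$-Lipschitz in $y_{j-1}$. By Lemma~\ref{lem:greedy}, the optimal solution is unique, and each $y_j(\lambda)$ equals its largest lower bound. In particular, $y(\lambda)$ is continuous and piecewise linear.

Restrict $\lambda$ to $[\frac14,1]$. Call a number \emph{low} if it is at most $0$ and \emph{high} if it is at least $\frac14$. Then $y_1(\frac14)$ is low and $y_1(1)$ is high. For $j\ge2$ we have three facts.
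\begin{itemize}
\item[(i)] If $y_{j-1}$ is low, the second numerator in (\ref{eq:three}) is at least $2-\frac34$. So $y_j$ is high.
\item[(ii)] If $y_{j-1}$ is high, the third numerator is at least $2^{12}-2^{11}-1$. So $y_j$ is high.
\item[(iii)] If $y_{j-1}=2^{-9}$, the second numerator is at most $32-32$ and the third is at most $128-128$. So $y_j$ is low.
\end{itemize}
Suppose that $y_{j-1}$ alternates between low and high along an increasing list of $2^{j-2}+1$ values of $\lambda$. Between each two consecutive values, insert one at which $y_{j-1}=2^{-9}$. Then $y_j$ is high at the old values and low at the new ones. By induction, $y_n$ alternates between low and high along a list of $2^{n-1}+1$ values. It thus crosses the level $\frac18$ at least $2^{n-1}$ times, in alternating directions. So its graph has at least $2^{n-1}$ linear pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
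The rows (\ref{eq:gate}) exclude $u=v=0$, so $u/(u+v)$ is continuous on $P$. Along the path it moves from $0$ to $1$. The path therefore meets each of the $K+1$ walls. One of its at most $K$ shadow paths meets two different walls. By continuity, that shadow path meets two consecutive walls, say $H_{k-1}$ and $H_k$.

Use the coordinates $(t,t',x)=(t_k,t_k',x)$, and write the objective of this shadow path as
\[
\ip{g(\lambda)}{x}-\theta(\lambda)\,t-\theta'(\lambda)\,t',
\]
where $g$, $\theta$ and $\theta'$ are affine in $\lambda$. Let $\lambda_-$ and $\lambda_+$ be the parameters of edges that meet $H_{k-1}$ and $H_k$, respectively. After reversing the path and its parameter if necessary, $\lambda_-\le\lambda_+$.

Since $t_{k-1}'=t'/M$ and $t_{k+1}=t/M$, Lemma~\ref{lem:wall} gives
\begin{align*}
0<\theta'\le4\theta/M,\qquad \|g\|_1&\le4\epsilon\theta &&\text{at }\lambda_-,\\
0<\theta\le4\theta'/M,\qquad \|g\|_1&\le4\epsilon\theta' &&\text{at }\lambda_+.
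\end{align*}
The conditions $\theta>0$, $\theta'>0$ and $\|g\|_1\le4\epsilon(\theta+\theta')$ are convex, so they hold on all of $[\lambda_-,\lambda_+]$.

The slope $s=\theta'w'/(\theta w)$ is continuous on this interval. It is at most $64/M<1$ at $\lambda_-$ and at least $M/64>2^{10}$ at $\lambda_+$. Hence it takes, in order, the values $s_0,\dots,s_N$ that Proposition~\ref{prop:cube} provides for $Q_k$. By (\ref{eq:order}), the shadow path contains, in the same order, vertices maximizing the corresponding objectives. By Lemma~\ref{lem:between} and Proposition~\ref{prop:cube}, their $x_1$-coordinates alternate in sign. So the shadow path has at least $N=2^{n-2}$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothed}]
At most $S$ normal variables are used, and $S\ge4$. They all satisfy $|G|\le2\sqrt{\log S}$ with probability at least $1-2S\cdot S^{-2}\ge\frac12$.

In part (a), this event implies $|W-1|\le\frac12$ for every weight, and hence (\ref{eq:weights}). In (\ref{eq:cube}) and (\ref{eq:chain}), every nonzero entry $\bar a$ of $(\bar A,\bar b)$ satisfies $\rho/|\bar a|\le2^{23}$. So the event also implies (\ref{eq:weights}) in part (b). Theorems~\ref{thm:fixed}--\ref{thm:multi} then give an expectation of at least $\frac12\cdot\frac1{13}\cdot2^{n-2}$.

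For the last claim, take the largest permitted $\sigma$. Then $d$, $m$, $1/\sigma$ and the encoding length are all bounded by a polynomial in $nK$, with $K=1$ for the first three theorems. Any polynomial in these quantities is $2^{o(n)}$.
\end{proof}

\begin{remark}\label{rmk:bounded}
Theorem~\ref{thm:multi} has a version for polytopes. Add the weighted row $u+v\le M^{2K+2}$, which makes $P$ bounded. The points $(u,v,x)=(0,4,0)$ and $(4M^{K+1},0,0)$ are feasible, so the optimal value of $v$ is still $0$. Start at a vertex that minimizes $v$ on the face $\{u=0\}$, and consider paths along which $v$ never increases. Such a path has $v\le4$, so it meets the walls only at points with $u+v\le4(1+M^{2K+1})$. The new row is not tight at those points, and it holds at the comparison point in Lemma~\ref{lem:between}. The proof of Theorem~\ref{thm:multi} therefore applies to these monotone paths without change.
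\end{remark}

\end{document}
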